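\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\title[An approximate Markov property for RWRE]
{An approximate Markov property and a dichotomy for random walks in
random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random walks in uniformly elliptic i.i.d.\ environments on
$\Z^d$, $d\geq2$, with no assumption of symmetry or weak disorder. We
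prove that, in every direction, the annealed probability of climbing to
height $n$ without going below the starting level is either
exponentially small, in which case the walk is ballistic the other way,
or at least $n^{-K\log\log n}$ at every large scale. The main tool is an
approximate Markov property of the annealed law, valid for all
independent elliptic environments. We deduce that the annealed rate
function is $o(|x|)$ at the origin exactly when there is no asymptotic
direction. We also show that the velocity and the exponential rate
vanish continuously at such laws.
\bigskip

\noindent\textsc{R\'esum\'e:}
Pour une marche al\'eatoire en milieu i.i.d.\ uniform\'ement elliptique,
la probabilit\'e moyenn\'ee d'atteindre la hauteur $n$ sans passer sous
le niveau de d\'epart est soit exponentiellement petite, et la marche est
alors balistique en sens inverse, soit minor\'ee par $n^{-K\log\log n}$.
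La preuve repose sur une propri\'et\'e de Markov approch\'ee de la loi
moyenn\'ee.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper is about the random walks in random environments (RWRE) that
have no asymptotic direction. We show that they can move in every
direction at an almost polynomial cost. We start with the model.

Let $d\geq 2$ and let $\mathcal P$ be the set of probability vectors with
positive entries indexed by the $2d$ unit vectors of $\Z^d$. An
environment is an element $\omega$ of $\mathcal P^{\Z^d}$. Under the
quenched law $P_{x,\omega}$, the walk $(X_t)_{t\geq0}$ starts at $x$ and
jumps from $z$ to $z+e$ with probability $\omega_z(e)$. When $\omega$ has
law $\PP$, the annealed law $P_x$ is the joint law of $\omega$ and the
walk. Except in Theorem~\ref{th:markov} and its proof, we take
$\PP=\mu^{\otimes\Z^d}$ with $\mu$ in
\[
\cM_\kappa=\{\mu:\ \mu(\omega_0(e)\geq\kappa\text{ for all }e)=1\},
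\]
where $\kappa>0$ is fixed.

The walk is transient in the direction $\ell\in S^{d-1}$ if
$X_t\cdot\ell\to+\infty$. It has asymptotic direction $\nu\in S^{d-1}$ if
$X_t/|X_t|\to\nu$, $P_0$-almost surely. Simenhaus \cite{SIM} proved that
an asymptotic direction exists if and only if the walk is almost surely
transient in each direction of some non empty open set. He asked how this
property compares with ballisticity and with Sznitman's conditions, and
how it can be checked. For $\mu\in\cM_\kappa$ the comparison is now
complete.
\begin{itemize}
\item[(a)] $X_t/t$ converges $P_0$-almost surely to a deterministic
velocity $v(\mu)$ \cite{SZ,ZER,ZM,OAI1}.
\item[(b)] If the walk is transient in the direction $\ell$ with positive
probability, then it is so almost surely \cite{ZM,OAI1}, and
$v(\mu)\cdot\ell>0$ \cite{OAI2}.
\item[(c)] In that case condition $(T)$ holds \cite[Corollary 5]{RRSW}.
In particular, the annealed probability of leaving
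$\{|x\cdot\ell|\leq n\}$ on the negative side decays exponentially
in~$n$.
\end{itemize}
So there is an asymptotic direction if and only if $v(\mu)\neq0$.

The remaining walks oscillate in every direction. They are understood in
special cases, such as balanced environments \cite{LAW}, small isotropic
perturbations of the simple walk \cite{BK} and walks with built-in cut
points \cite{BSZ}, but very little is known about them in general. We
study them through the climbing probability
\[
q_\ell(n)=P_0\big(X\text{ reaches }\{x\cdot\ell\geq n\}
\text{ before }\{x\cdot\ell<0\}\big),\qquad n>0.
\]
For the simple random walk it is of order $1/n$. Ellipticity alone gives
only $q_\ell(n)\geq e^{-Cn}$ for $n\geq 1$. Our main result is the
following.

\begin{theorem}\label{th:main}
There is a constant $K=K(d,\kappa)$ such that, for every
$\mu\in\cM_\kappa$ and every $\ell\in S^{d-1}$, the three statements
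below are equivalent.
\begin{itemize}
\item[\textit{i})] The walk has an asymptotic direction $\nu$, and
$\nu\cdot\ell<0$.
\item[\textit{ii})] $q_\ell(n)$ decays exponentially in $n$.
\item[\textit{iii})] $q_\ell(n)<n^{-K\log\log n}$ for at least one
$n\geq16$.
\end{itemize}
In particular, a walk without asymptotic direction satisfies
\[
q_\ell(n)\geq n^{-K\log\log n}\qquad
\text{for all }\ell\in S^{d-1}\text{ and all }n\geq16 .
\]
\end{theorem}

Statement \textit{iii}) is a criterion for the existence of an asymptotic
direction that involves one direction and one scale. It requires no
control of the transverse motion.

The main difficulty is that $P_0$ is not Markovian. Suppose that the walk
reaches a set $A$, and that a new walk started at any point of $A$ has a
good chance to reach a set $B$. We would like to conclude that the first
walk has a fair chance to reach $B$. But on its way to $A$ it has biased
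the environment, and nothing prevents it from running into its own past
afterwards. The next theorem shows that the conclusion is nevertheless
true, up to logarithms. We write $T_U$ for the exit time from a set $U$
and $H_A$ for the hitting time of a set $A$, and we put
$\varphi(s)=s\log(e/s)$, with $\varphi(0)=0$.

\begin{theorem}\label{th:markov}
Let $\PP$ be any product measure on $\mathcal P^{\Z^d}$. Let $U\subset\Z^d$
be finite, $A\subset U$ and $B\subset\Z^d\setminus U$. Assume that
\[
P_z(X_{T_U}\in B)\geq p>0\qquad\text{for all }z\in A,
\]
and let $N\geq\max(2,|A|,1/p)$. Then, for every $y\in U$,
\begin{equation}\label{eq:markov}
\varphi\big(P_y(X_{T_U}\in B)\big)\ \geq\
\frac{10^{-6}\,p^2}{(\log N)^3}\ P_y(H_A<T_U).
\end{equation}
\end{theorem}

A Markov chain would satisfy $P_y(X_{T_U}\in B)\geq p\,P_y(H_A<T_U)$. In
Theorem~\ref{th:markov} the sites need not have the same law, there is no
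ellipticity constant, and the bound does not depend on the dimension or
on the size of~$U$.

We use this inequality to show that a walk cannot remain in a slab over a
very long distance. Put
\[
\cS_n=\{x\in\Z^d:\ |x\cdot\ell|<n\},\qquad
Q_L=\{x\in\Z^d:\ |x|_\infty\leq L\}.
\]

\begin{proposition}\label{prop:slab}
There is a constant $K_0=K_0(d,\kappa)$ such that, for all
$\mu\in\cM_\kappa$, $\ell\in S^{d-1}$, $n\geq16$ and all integers
$L\geq n^{K_0\log\log n}$,
\[
P_0(T_{Q_L}\leq T_{\cS_n})\leq\exp(-L^{1/3}).
\]
\end{proposition}

Theorem~\ref{th:main} has two consequences. Varadhan \cite{VAR} proved
that under $P_0$ the variables $X_t/t$ satisfy a large deviation
principle with a convex rate function~$I_a$.

\begin{corollary}\label{cor:ld}
The walk has no asymptotic direction if and only if $I_a(x)=o(|x|)$ as
$x\to0$. In that case there is $C=C(d,\kappa)$ such that, for all small
$x\neq0$,
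\[
I_a(x)\leq C\,|x|\,\frac{\big(\log\log(1/|x|)\big)^2}{\log(1/|x|)} .
\]
\end{corollary}

When the walk first reaches $\{x\cdot\ell\geq m\}$, it has not used the
environment at its present height or above. Hence
$q_\ell(m+n)\geq q_\ell(m)q_\ell(n)$, and we may define
\[
\gamma_\ell(\mu)=\lim_{n\to\infty}\frac{-\log q_\ell(n)}n
=\inf_{n\in\mathbb N,\ n\geq1}\frac{-\log q_\ell(n)}n,\qquad
\gamma(\mu)=\sup_{\ell\in S^{d-1}}\gamma_\ell(\mu).
\]
The number $\gamma(\mu)$ plays the role of an inverse correlation length.
The second corollary says that the transition to ballistic behavior is
continuous.

\begin{corollary}\label{cor:cont}
For $\mu\in\cM_\kappa$, $\gamma(\mu)=0$ if and only if $v(\mu)=0$. If
these quantities vanish and $\mu_k\to\mu$ weakly in $\cM_\kappa$, then
$\gamma(\mu_k)\to0$ and $v(\mu_k)\to0$.
\end{corollary}

Let us compare these statements with earlier work. The closest result to
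Theorem~\ref{th:main} is the polynomial criterion of Berger, Drewitz and
Ram\'irez \cite{BDR}, which refines Sznitman's effective criterion
\cite{SZN} and which we use in the last step of the proof. It implies
that a walk with zero velocity misses the front face of a large box with
at least polynomial probability. It does not say whether the walk then
leaves by the back or by the sides, so it gives no lower bound on
$q_\ell$. Proposition~\ref{prop:slab} is what rules out the sides.
Ram\'irez, Rolla, Sabot and Weng \cite[Theorem 2.6]{RRSW} proved that the
annealed and quenched rate functions are $o(|x|)$ when a centered, non
degenerate annealed central limit theorem holds. Corollary~\ref{cor:ld}
removes this assumption for the annealed rate function.

The proof of Theorem~\ref{th:markov} starts from a known fact: two walks
in the same environment behave as independent annealed walks until one
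meets the path of the other. This is the basis of the planar zero--one
law \cite{ZM}. It is combined with posterior martingales in the proof of
the zero--one law for $d\geq3$ \cite{OAI1}. Our identity
\eqref{eq:tangent} is of the type used to decouple tangent sequences
\cite{DG}. The pruning in rounds, in Lemmas~\ref{lem:prune}
to~\ref{lem:upper}, is new as far as we know. Gluing estimates of
Russo--Seymour--Welsh type for walks in one-dimensional dynamic
environments were obtained in \cite{BHKT} from planarity, which is not
available here.

Our results fall short of the expected picture in several ways. We
believe that the factor $\log\log n$ is not needed. It comes from the
logarithm in \eqref{eq:markov}, which we cannot remove. We do not obtain
the quenched version of Corollary~\ref{cor:ld}. Finally, we do not decide
whether a walk without asymptotic direction is recurrent for $d=2$ and
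transient for $d\geq3$.

All proofs are in the second section. We write $\EE$ for the expectation
under $\PP$, $\cF_t=\sigma(X_0,\dots,X_t)$, and $\log$ for the natural
logarithm. The \emph{departure sites} of a finite path $(x_0,\dots,x_t)$
are $x_0,\dots,x_{t-1}$. The quenched probability of a path depends on
$\omega$ only at these sites. We will use the inequality
$\varphi(s)\leq2\sqrt s$ on $[0,1]$. We will also use that, for
$\mu\in\cM_\kappa$,
\begin{equation}\label{eq:below}
\Big\{\inf_t X_t\cdot\ell>-\infty\Big\}=\{X_t\cdot\ell\to+\infty\}
\qquad P_0\text{-a.s.}
\end{equation}
Indeed, each visit below a given level gives the walk a fixed positive
quenched chance to go below any other given level in a bounded number of
steps.

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{th:markov}]
We may assume that $A$ is not empty. Write $T=T_U$, which is almost
surely finite, and
\[
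u_\omega(x)=P_{x,\omega}(X_T\in B).
\]
The idea is to send auxiliary walks, called probes, from $A$. If a probe
meets the path of our walk and then reaches $B$, the walk could have done
the same. The danger is that nearly all the probes which meet the path
are bound to fail. We therefore stop each probe when its prospects become
poor, judging from what the earlier probes have revealed.

A \emph{rule} $\rho$ assigns a number in $[0,1]$ to every finite path
that starts in $A$ and has all its departure sites in $U$. This number
must not increase when the path is extended. Along a trajectory $X$
started in $A$ we write $\rho_t=\rho(X_0,\dots,X_{t\wedge T})$.

A \emph{probe with rule $\rho$} is a walk in the environment $\omega$,
started at a uniform point of $A$, together with an independent variable
$\xi$ uniform on $(0,1]$. It is stopped at time
\[
\zeta=T\wedge\inf\{t\geq0:\ \rho_t<\xi\}.
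\]
Its \emph{trace} is the path $(X_0,\dots,X_\zeta)$. It \emph{touches} a
set $D\subset U$ if $D$ contains a departure site of its trace. It
\emph{succeeds} if $\xi\leq\rho_T$ and $X_T\in B$. Given $\omega$, the
probability of touching $D$, and that of touching $D$ and succeeding, are
\begin{align*}
h_\rho(D)&=\frac1{|A|}\sum_{z\in A}E_{z,\omega}[\rho_{H_D};\ H_D<T],\\
g_\rho(D)&=\frac1{|A|}\sum_{z\in A}E_{z,\omega}[\rho_T;\ H_D<T,\ X_T\in B].
\end{align*}
Both are non decreasing in $D$ and in $\rho$. The quenched Markov
property at time $H_D$ gives
\begin{equation}\label{eq:gh}
g_\rho(D)\leq h_\rho(D)\max_{x\in D}u_\omega(x),
\end{equation}
both sides being zero if $D$ is empty.

The first step is to improve a rule so that a probe which has not been
stopped keeps a fair chance of success.

\begin{lemma}\label{lem:prune}
Let $\QQ$ be any law on $\mathcal P^{\Z^d}$, with expectation $\EE^\QQ$
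and annealed expectations $E^\QQ_z$. Let $\rho$ be a rule, $a\in(0,1)$
and $\lambda\geq2$. There is a rule $\rho'\leq\rho$ such that, for all
$z\in A$ and all $D\subset U$,
\begin{align}
E^\QQ_z[\rho'_T;\ X_T\in B]&\geq E^\QQ_z[\rho_T;\ X_T\in B]-a,
\label{eq:loss}\\
\EE^\QQ[g_{\rho'}(D)]&\geq\frac a{8\lambda}
\Big(\EE^\QQ[h_{\rho'}(D)]-2^{-\lambda}\Big).\label{eq:chance}
\end{align}
\end{lemma}

\begin{proof}
Fix $z\in A$ and put $W=\rho_T\one_{\{X_T\in B\}}$. As $W\leq\rho_t$ for
all $t$, we can write
\[
E^\QQ_z[W\mid\cF_t]=s_t\rho_t,
\]
where $s_t\in[0,1]$ is a function of $(X_0,\dots,X_{t\wedge T})$. We take
$s_t=0$ when $\rho_t=0$. Define
\[
m_t=\min(a,s_0,\dots,s_t),\qquad \rho'_t=\rho_t\,(m_t/a)^\lambda .
\]
This is a rule, and $\rho'\leq\rho$.

Let $\tau\leq T$ be a stopping time and let $b\geq0$ be
$\cF_\tau$-measurable. Let $\sigma$ be the first time $t\geq\tau$ with
$s_t<b$. By optional stopping,
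\begin{equation}\label{eq:stop}
E^\QQ_z[W;\ \sigma<\infty\mid\cF_\tau]
=E^\QQ_z[s_\sigma\rho_\sigma;\ \sigma<\infty\mid\cF_\tau]\leq b\,\rho_\tau .
\end{equation}
Take first $\tau=0$ and $b=a$. On $\{\sigma=\infty\}$ we have
$\rho'_T=\rho_T$, so \eqref{eq:stop} gives \eqref{eq:loss}.

Take now $\tau=H_D\wedge T$ and $b=(1-1/\lambda)m_\tau$. Since
$s_\tau\geq m_\tau$, \eqref{eq:stop} gives
\[
E^\QQ_z[W;\ \sigma=\infty\mid\cF_\tau]\geq(s_\tau-b)\rho_\tau
\geq m_\tau\rho_\tau/\lambda .
\]
On $\{\sigma=\infty\}$ we have $m_T\geq b$, and so
$(m_T/a)^\lambda\geq\frac14(m_\tau/a)^\lambda$. Therefore
\[
E^\QQ_z[\rho'_T;\ X_T\in B\mid\cF_\tau]\geq\frac{m_\tau\rho'_\tau}{4\lambda}
\geq\frac a{8\lambda}\big(\rho'_\tau-2^{-\lambda}\big).
\]
The last inequality holds because $\rho'_\tau\leq2^{-\lambda}$ when
$m_\tau<a/2$. Integrating over $\{H_D<T\}$ and averaging over $z$ gives
\eqref{eq:chance}.
\end{proof}

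We now fix
\[
r=\lceil\log_2N\rceil,\qquad a=\frac p{2(r+1)},\qquad\lambda=2r+4,
\]
sample $\omega$ with law $\PP$, and send probes in rounds $i=0,\dots,r$.
Let $\mathcal Z_i$ be the list of the traces of all the probes of rounds
$0,\dots,i-1$. It takes countably many values, and $\mathcal Z_0$ is
empty. Start from $\rho^{(-1)}\equiv1$. Let $\rho^{(i)}$ be the rule
obtained by applying Lemma~\ref{lem:prune} to $\rho^{(i-1)}$, with $\QQ$
equal to the conditional law of $\omega$ given $\mathcal Z_i$. Round $i$
consists of $2^i$ probes with rule $\rho^{(i)}$, independent given
$\omega$ and $\mathcal Z_i$. Note that $\rho^{(i)}$ is a deterministic
function of $\mathcal Z_i$.

Denote by $\bP$ and $\bE$ the law and the expectation of this
construction. Write $h_i$ and $g_i$ for $h_{\rho^{(i)}}$ and
$g_{\rho^{(i)}}$. For $0\leq i\leq r+1$, let $\cN_i(D)$ be the event that
no probe of rounds $0,\dots,i-1$ touches $D$. It is determined by
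$\mathcal Z_i$.

\begin{lemma}\label{lem:lower}
For every deterministic set $D\subset U$ that intersects $A$,
\[
\sum_{i=0}^r2^i\,\bE[g_i(D);\ \cN_i(D)]\geq\frac{p^2}{128(r+1)\lambda}.
\]
\end{lemma}

\begin{proof}
A union bound over the probes of round $i$ gives
\[
2^i\,\bE[h_i(D);\ \cN_i(D)]\geq\bP(\cN_i(D))-\bP(\cN_{i+1}(D)).
\]
We apply \eqref{eq:chance} conditionally on $\mathcal Z_i$ and sum over
$i$. The sum in the lemma is then at least
\begin{equation}\label{eq:sum}
\frac a{8\lambda}\Big(1-\bP(\cN_{r+1}(D))-2^{r+1-\lambda}\Big).
\end{equation}
Here $2^{r+1-\lambda}=2^{-r-3}\leq1/(8N)\leq p/8$.

Choose $z\in D\cap A$, and let $\eta$ be the value of $\rho^{(r)}$ on the
path reduced to the point $z$. Applying \eqref{eq:loss} conditionally on
$\mathcal Z_i$, for $i=r,\dots,0$, we get
\[
\bE[\eta]\geq\bE\big[E_{z,\omega}[\rho^{(r)}_T;\ X_T\in B]\big]
\geq P_z(X_T\in B)-(r+1)a\geq p/2 .
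\]
Each probe of round $r$ touches $D$ with conditional probability
$h_r(D)\geq\eta/N$, and there are at least $N$ of them. Hence
\[
1-\bP(\cN_{r+1}(D))\geq\bE[1-e^{-\eta}]\geq\tfrac12\bE[\eta]\geq p/4 .
\]
So \eqref{eq:sum} is at least $ap/(64\lambda)$, which is the claimed
bound.
\end{proof}

We next sort the successful probes according to the earliest point of a
given path that they touch. For a path $(y_0,\dots,y_t)$ in $U$, put
$D_s=\{y_0,\dots,y_s\}$ and $D_{-1}=\emptyset$, and define
\[
F(y_0,\dots,y_t;\omega)=\sum_{i=0}^r2^i\,
\bE\Big[\big(g_i(D_t)-g_i(D_{t-1})\big)\one_{\cN_i(D_t)}\ \Big|\ \omega\Big]
\ \geq0 .
\]
The conditional expectation is the sum over the possible values of
$\mathcal Z_i$, weighted by their quenched probabilities. It is thus
defined for every $\omega$.

\emph{The function $F(y_0,\dots,y_t;\cdot)$ does not depend on the
environment in $D_{t-1}$.} Indeed, consider a value of $\mathcal Z_i$ for
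which $\cN_i(D_t)$ holds. This value determines the rules
$\rho^{(0)},\dots,\rho^{(i)}$. Its quenched probability involves $\omega$
only at the departure sites of its traces, which lie outside $D_t$. For
this value, $g_i(D_t)-g_i(D_{t-1})$ is the quenched probability that a
probe succeeds and touches $y_t$ without touching $D_{t-1}$. This is a
sum over paths with no departure site in $D_{t-1}$.

\begin{lemma}\label{lem:upper}
For every $\omega$ and every path $(y_0,\dots,y_k)$ in $U$,
\[
\sum_{t=0}^kF(y_0,\dots,y_t;\omega)\leq2(r+1)\max_{t\leq k}u_\omega(y_t).
\]
\end{lemma}

\begin{proof}
The events $\cN_i(D_t)$ decrease with $t$. Let $\theta_i$ be the largest
$t\in\{-1,\dots,k\}$ for which $\cN_i(D_t)$ holds. The sum over $t$
telescopes, so the left-hand side equals
$\sum_i2^i\,\bE[g_i(D_{\theta_i})\mid\omega]$. By \eqref{eq:gh}, it is
enough to prove that
\[
\bE[h_i(D_{\theta_i})\mid\omega]\leq2^{1-i}.
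\]
This is clear for $i=0$. For $i\geq1$ we have $h_i\leq h_{i-1}$, because
$\rho^{(i)}\leq\rho^{(i-1)}$. Condition on $\omega$ and
$\mathcal Z_{i-1}$, so that $t\mapsto h_{i-1}(D_t)$ is a fixed non
decreasing sequence. Let $x\in(0,1)$, and let $t_x$ be the first $t$, if
any, with $h_{i-1}(D_t)>x$. If $h_{i-1}(D_{\theta_i})>x$, then
$\theta_i\geq t_x$, and none of the $2^{i-1}$ probes of round $i-1$
touches $D_{t_x}$. This has conditional probability at most
$(1-x)^{2^{i-1}}$. The integral of this bound over $x$ is less than
$2^{1-i}$.
\end{proof}

We can now bring in the walk started at $y$. The quenched probability of
$(y_0,\dots,y_t)$ depends only on the environment in $D_{t-1}$, and
$F(y_0,\dots,y_t;\omega)$ depends only on the environment outside
$D_{t-1}$. Since $\PP$ is a product measure, the two are independent. Put
$\bar F(y_0,\dots,y_t)=\EE[F(y_0,\dots,y_t;\omega)]$. Summing over all
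the paths in $U$ that start at $y$, we obtain
\begin{equation}\label{eq:tangent}
E_y\Big[\sum_{t<T}F(X_0,\dots,X_t;\omega)\Big]
=E_y\Big[\sum_{t<T}\bar F(X_0,\dots,X_t)\Big].
\end{equation}
By Lemma~\ref{lem:upper}, the left-hand side is at most
$2(r+1)E_y[u^*]$, where $u^*=\max_{t<T}u_\omega(X_t)$.

For the right-hand side, take a deterministic path $(y_0,\dots,y_k)$ in
$U$. As $\cN_i(D_k)\subset\cN_i(D_t)$ for $t\leq k$,
\[
\sum_{t=0}^k\bar F(y_0,\dots,y_t)\geq
\sum_{i=0}^r2^i\,\bE[g_i(D_k);\ \cN_i(D_k)].
\]
Lemma~\ref{lem:lower} applies whenever the path visits $A$. Since
$\lambda=2(r+2)$ and $r+2\leq6\log N$, it follows that
\[
E_y[u^*]\geq\frac{p^2\,P_y(H_A<T)}{512\,(r+2)^3}
\geq\frac{10^{-6}\,p^2}{(\log N)^3}\,P_y(H_A<T).
\]

Finally, let $\beta=P_y(X_T\in B)$. For $x\in(0,1]$, the quenched Markov
property at the first time when $u_\omega(X_t)\geq x$ gives
$P_y(u^*\geq x)\leq\beta/x$. Hence
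\[
E_y[u^*]\leq\int_0^1\min(1,\beta/x)\,dx=\varphi(\beta),
\]
and \eqref{eq:markov} is proved.
\end{proof}

From now on, $\PP=\mu^{\otimes\Z^d}$ with $\mu\in\cM_\kappa$.

\begin{proof}[Proof of Proposition \ref{prop:slab}]
Say that an integer $R$ is \emph{admissible for $n$} if
\[
P_0(T_{\cS_n}<T_{Q_R})\geq1/2 .
\]
This remains true if $R$ is increased or $n$ is decreased. The next lemma
shows that doubling $n$ costs only a power of $\log R$.

\begin{lemma}\label{lem:double}
There is $R_0=R_0(d)$ with the following property. If $n\geq1$ and
$R\geq R_0$ is admissible for $n$, then for all integers $1\leq j\leq R$,
\[
P_0(T_{Q_{10jR}}\leq T_{\cS_{2n}})\leq\exp\big(-j(\log R)^{-300}\big).
\]
\end{lemma}

\begin{proof}
We will use Theorem~\ref{th:markov} with $N=R^{3d}$. We choose $R_0$ so
large that $\log R\geq4$, that $10^{-6}(\log N)^{-3}\geq32(\log R)^{-4}$,
and that $N$ exceeds the values of $|A|$ and $1/p$ met below. Then
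\eqref{eq:markov} implies
\begin{equation}\label{eq:glue}
P_y(X_{T_U}\in B)^{1/2}\geq16\,p^2(\log R)^{-4}P_y(H_A<T_U).
\end{equation}

We first glue four crossings. For $k\geq1$, put
\[
U_k=\{x\in Q_{kR}:\ -n<x\cdot\ell<kn\},\qquad
B_k=\{x\in Q_{kR}:\ x\cdot\ell\geq kn\},
\]
and $\alpha_k=P_0(X_{T_{U_k}}\in B_k)$. Replacing $\ell$ by $-\ell$ does
not change the slabs, so we may assume that $\alpha_1\geq1/4$.

Let $k\leq3$, and take $U=U_{k+1}$, $B=B_{k+1}$ and
$A=\{x\in B_k:\ x\cdot\ell<kn+1\}$. Then $A\subset U$ and
$P_0(H_A<T_U)\geq\alpha_k$. A walk that starts at $z\in A$ and leaves
$z+U_1$ through $z+B_1$ must leave $U$ through $B$. So we can take
$p=1/4$ in \eqref{eq:glue}, which gives
\begin{equation}\label{eq:rsw}
\alpha_{k+1}\geq\alpha_k^2(\log R)^{-8}.
\end{equation}
Starting from $\alpha_1\geq(\log R)^{-1}$, we get
$\alpha_4\geq(\log R)^{-64}$.

We now let the walk make one attempt to leave $\cS_{2n}$ in each of
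several annuli. For $j\geq0$ put $\tau_j=T_{Q_{9jR}}$ and
$\mathcal E_j=\{\tau_j<T_{\cS_{2n}}\}$. Fix $j<R$ and condition on a path
$(X_0,\dots,X_{\tau_j})$ for which $\mathcal E_j$ holds. The quenched
probability of this path is a product of functions of single sites of
$Q_{9jR}$. So the conditional law of $\omega$ is a product measure, with
marginal $\mu$ at each site outside $Q_{9jR}$. We apply \eqref{eq:glue}
to this measure, with $y=X_{\tau_j}$ and
\begin{gather*}
U=\cS_{2n}\cap Q_{9(j+1)R},\qquad B=\Z^d\setminus\cS_{2n},\\
A=\{z\in\cS_{2n}:\ |z|_\infty=(9j+5)R\}.
\end{gather*}
For $z\in A$, the cube $z+Q_{4R}$ is contained in
$Q_{9(j+1)R}\setminus Q_{9jR}$. A walk started at $z$ therefore still has
annealed probability $\alpha_4$ to leave $z+U_4$ through $z+B_4$. If it
does, it climbs by at least $4n$ inside that cube, and so it leaves $U$
through $B$. We can thus take $p=(\log R)^{-64}$.

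Let $\beta$ be the conditional probability that $\mathcal E_{j+1}$ fails.
This is the probability that the walk from $y$ leaves $U$ through $B$. If
it leaves $U$ elsewhere, it has visited $A$ before. So \eqref{eq:glue}
gives
\[
\beta^{1/2}\geq16(\log R)^{-132}(1-\beta).
\]
Hence $\beta\geq\min\big(1/2,(\log R)^{-264}\big)\geq(\log R)^{-300}$. By
induction, $P_0(\mathcal E_j)\leq\exp(-j(\log R)^{-300})$ for $j\leq R$.
For $j\geq1$, the event in the lemma is contained in $\mathcal E_j$.
\end{proof}

Take $j=\lceil(\log R)^{300}\rceil$ in Lemma~\ref{lem:double}, and
increase $R_0$ if necessary. We see that if $R\geq R_0$ is admissible for
$n$, then $\lfloor R(\log R)^{301}\rfloor$ is admissible for $2n$.

There is a unit vector $e\in\Z^d$ with $e\cdot\ell\geq1/\sqrt d$. From
any point of $\cS_1$, making $\lceil2\sqrt d\rceil$ steps along $e$ takes
the walk out of $\cS_1$. By uniform ellipticity, some integer
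$R_*\geq R_0$, depending only on $d$ and $\kappa$, is therefore
admissible for~$1$. Iterating, we find integers $e^{x_k}$ admissible for
$2^k$, with
\[
x_0=\log R_*,\qquad x_k\leq x_{k+1}\leq x_k+301\log x_k .
\]
Choose $C=C(d,\kappa)\geq x_0$ so large that
$301(\log C+2\log m)\leq C\log m$ for all $m\geq2$. Then, by induction,
$x_k\leq C(k+2)\log(k+2)$. Taking $k=\lceil\log_2n\rceil$, we conclude
that for $n\geq16$ every integer $R\geq n^{C'\log\log n}$ is admissible
for $n$, where $C'=C'(d,\kappa)$.

Now let $L\geq n^{K_0\log\log n}$ and $R=\lfloor\sqrt{L/10}\rfloor$. If
$K_0$ is large enough, then $R$ is admissible for $n$, $R\geq R_0$ and
$R(\log R)^{-300}\geq L^{1/3}$. Lemma~\ref{lem:double} with $j=R$ gives
the proposition.
\end{proof}

\begin{rem}
Suppose that $\mu$ is invariant under $e\mapsto-e$. Then
$\alpha_1\geq1/4$ for both $\ell$ and $-\ell$. The proof of
\eqref{eq:rsw} works for any fixed $k$ once $R$ is large, and we can take
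$\log R$ of order $\log n\log\log n$. So, for $n\geq16$, the walk reaches
$\{x\cdot\ell\geq kn\}$ before $\{x\cdot\ell\leq-n\}$ with annealed
probability at least $(\log n)^{-C}$, where $C=C(d,\kappa,k)$. This is an
estimate of Russo--Seymour--Welsh type, valid in every dimension and at
every strength of disorder.
\end{rem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Under \textit{i}), the walk is transient in the direction $-\ell$, by
\eqref{eq:below}. Then \textit{ii}) follows from the fact (c) of the
introduction. It is clear that \textit{ii}) implies \textit{iii}).

It remains to prove that \textit{iii}) implies \textit{i}). This part
does not use (a), (b) or (c). It relies on the following criterion, which
is Theorem 1.6 of \cite{BDR} (see Definition 3.2 there), combined with
the law of large numbers under $(T')$ of \cite{SZN}.

\smallskip
\emph{Let $(l,l_2,\dots,l_d)$ be an orthonormal basis, and let $L$ be an
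even integer larger than a constant $c_0(d,\kappa)$. Consider the box}
\[
\{x\in\Z^d:\ -L/2<x\cdot l<L,\ \ |x\cdot l_j|<25L^3\text{ for }j\geq2\}.
\]
\emph{Its front face is the set of outer boundary points with
$x\cdot l\geq L$ and $|x\cdot l_j|<25L^3$ for $j\geq2$. Assume that, for
every $x$ with $L/3\leq x\cdot l<L$ and $|x\cdot l_j|<L^3$ for $j\geq2$,
the $P_x$-probability of not leaving the box through its front face is
less than $L^{-15d-6}$. Then $X_t/t$ converges $P_0$-almost surely to a
deterministic vector $v$ with $v\cdot l>0$.}
\smallskip

Let $K=2K_0(18d+9)$, and let $n$ be as in \textit{iii}). Choose an even
integer $L$ between $n^{K_0\log\log n}$ and $n^{2K_0\log\log n}$. Then
$q_\ell(n)\leq L^{-18d-9}$. Increasing $K_0$ beforehand, we may assume
that $L$ exceeds $2n$ and any given constant depending on $d$ and
$\kappa$.

Call the exit from $\cS_n$ \emph{regular} if $T_{\cS_n}<T_{Q_L}$ and
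$X_{T_{\cS_n}}\cdot\ell\leq-n$. Suppose instead that
$T_{\cS_n}<T_{Q_L}$ and $X_{T_{\cS_n}}\cdot\ell\geq n$. Let $y\in Q_L$ be
a lowest point of the path up to time $T_{\cS_n}$. After its first visit
to $y$, the walk climbs by $n$ without going below the height of $y$. For
a fixed $y$, the quenched Markov property at time $H_{\{y\}}$ bounds the
annealed probability of such a climb by $q_\ell(n)$. Together with
Proposition~\ref{prop:slab}, this gives
\[
\varepsilon:=P_0(\text{the exit from }\cS_n\text{ is not regular})
\leq(2L+1)^dL^{-18d-9}+e^{-L^{1/3}} .
\]

Put $\sigma_0=0$, and let $\sigma_{k+1}$ be the first time after
$\sigma_k$ at which the walk leaves $X_{\sigma_k}+\cS_n$. Regularity of
this exit is defined by translation. If the first $k$ exits are regular,
then $X_{\sigma_k}\in Q_{kL}$. By the quenched Markov property, and a
union bound over $k$ and over the value of $X_{\sigma_k}$, the first $L$
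exits are all regular except on an event of probability at most
\[
L\,(2L^2+1)^d\,\varepsilon<L^{-15d-6}.
\]
When they are all regular, the walk reaches $\{x\cdot\ell\leq-L\}$ while
it stays in $Q_{L^2}\cap\{x\cdot\ell<n\}$. Take $l=-\ell$ and translate
this event to any of the starting points in the criterion. The walk then
leaves the box through its front face. So $X_t/t\to v$ with
$v\cdot\ell<0$, and \textit{i}) holds with $\nu=v/|v|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ld}]
If the walk has an asymptotic direction, then the derivative of $I_a$ at
$0$ in the direction $-v$ is positive \cite[Remark 4]{RRSW}. So $I_a(x)$
is not $o(|x|)$.

Assume that there is no asymptotic direction. By Varadhan's lemma and the
convexity of $I_a$, the limit
$\Lambda(\theta)=\lim_t t^{-1}\log E_0[e^{\theta\cdot X_t}]$ exists, and
$I_a$ is the Legendre transform of $\Lambda$.

Fix $\ell$ and $n\geq16$, and put $m=\lceil n\sqrt d\rceil$. From any
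point, the walk climbs by $n$ along a straight line of $m$ steps with
quenched probability at least $\kappa^m$. So $q_\ell(n)\geq\kappa^m$, and
the probability of staying in $\{0\leq x\cdot\ell<n\}$ for $jm$ steps is
at most $(1-\kappa^m)^j$. Hence there is an integer $t_n\leq e^{Cn}$,
with $C=C(d,\kappa)$, such that the climb defining $q_\ell(n)$ is
completed by time $t_n$ with probability at least $q_\ell(n)/2$.

Successive climbs have disjoint sets of departure sites. So with
probability at least $(q_\ell(n)/2)^k$, the walk reaches height $kn$ by
time $kt_n$. Put
\[
\theta_n=\frac{K\log n\log\log n+2}{n}.
\]
By Theorem~\ref{th:main}, for every $k\geq1$,
\[
\sum_{t\leq kt_n}E_0\big[e^{\theta_nX_t\cdot\ell}\big]
\geq\big(e^{n\theta_n}q_\ell(n)/2\big)^k\geq e^k .
\]
It follows that $\Lambda(\theta_n\ell)\geq1/t_n\geq e^{-Cn}$ for every
$\ell\in S^{d-1}$.

Since $\Lambda$ is convex and $\Lambda(0)=0$, we get
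$\Lambda(\theta)\geq e^{-Cn}|\theta|/\theta_n$ whenever
$|\theta|\geq\theta_n$. As $\theta_n\to0$, this also shows that
$\Lambda\geq0$ everywhere. If $n$ is so large that $\theta_n\leq1$, and
$|x|=e^{-Cn}$, then
\[
I_a(x)=\sup_\theta\big(\theta\cdot x-\Lambda(\theta)\big)\leq\theta_n|x|.
\]
Substituting $n=C^{-1}\log(1/|x|)$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
The first assertion follows from Theorem~\ref{th:main}. Let now
$v(\mu)=0$ and $\mu_k\to\mu$. We show the law by a superscript. The
annealed probability of a finite path is a product of moments of the law,
so it is continuous for weak convergence.

To prove that $\gamma(\mu_k)\to0$, it is enough, by compactness of the
sphere and passage to subsequences, to show that
$\gamma_{\ell_k}(\mu_k)\to0$ whenever $\ell_k\to\ell$. Fix an integer
$n\geq16$ and a unit vector $e\in\Z^d$ with $e\cdot\ell>0$. Consider the
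paths made of the step $e$ followed by a climb of height $n$ in the
direction $\ell$. They define disjoint events, and some finite set of
them has total $P_0^\mu$-probability at least $\kappa q^\mu_\ell(n)/2$.
These paths have positive height after time $0$ and end strictly above
height $n$. For large $k$, the same is true in the direction $\ell_k$.
Hence
\[
\liminf_kq^{\mu_k}_{\ell_k}(n)\geq\kappa\, q_\ell^\mu(n)/2,
\]
and Theorem~\ref{th:main} gives
\[
\limsup_k\gamma_{\ell_k}(\mu_k)\leq
\frac{K\log n\log\log n+\log(2/\kappa)}n .
\]
We conclude by letting $n\to\infty$.

For the velocity we use a stationary limit, in the spirit of \cite{VAR}
and \cite{ZER}. Suppose that, along a subsequence,
$v(\mu_k)\cdot e\geq c>0$ for some unit vector $e\in\Z^d$. Let $\eta_t$
be the indicator that $X_t\cdot e>X_s\cdot e$ for all $s<t$, and let
$\Delta_t=(X_{t+1}-X_t)\cdot e$. Under $P_0^{\mu_k}$, the times with
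$\eta_t=1$ have asymptotic frequency at least $c$. Choose $t_k\geq k$
such that their expected frequency in $[0,t_k)$ is at least $c/2$. Let
$\pi_k$ be the law of $(\eta_{s+t},\Delta_{s+t})_{t\geq0}$, where $s$ is
an independent uniform integer in $[0,t_k)$. Along a further subsequence,
$\pi_k$ converges to a shift invariant law $\pi$ with
$\pi(\eta_0=1)\geq c/2$.

Put $Y_t=\Delta_0+\dots+\Delta_{t-1}$. Under each $\pi_k$, and hence
under $\pi$, we have $Y_t=\eta_1+\dots+\eta_t$ on
$\{\eta_0=\eta_t=1\}$. By the ergodic theorem, $Y_t/t$ and
$(\eta_1+\dots+\eta_t)/t$ converge $\pi$-almost surely, and the second
limit is positive almost surely on $\{\eta_0=1\}$. So $Y_t\to+\infty$ on
this event, and there is an integer $m$ such that
\[
\pi(\eta_0=1,\ Y_t\geq0\text{ for all }t\geq m)>c/4 .
\]

Fix $n>m$. At a time $s$ with $\eta_s=1$, the walk has not used the
environment at its present height or above. A continuation of length $n$
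with $Y_t\geq0$ for $m\leq t\leq n$ makes at most $m$ steps from lower
sites. Each of these steps has quenched probability between $\kappa$
and~$1$. The conditional probability of such a continuation is therefore
at most $\kappa^{-m}$ times its probability for a new annealed walk. So,
for large $k$,
\[
P_0^{\mu_k}(X_t\cdot e\geq0\text{ for }m\leq t\leq n)\geq\kappa^mc/4 .
\]
Let $k\to\infty$ and then $n\to\infty$. By \eqref{eq:below}, the walk
with law $\mu$ is transient in the direction $e$ with positive
probability. By (b), $v(\mu)\neq0$, which is a contradiction.
\end{proof}

\end{document}
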